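\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Cmax}{\mathcal{C}_{\max}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\size}{size}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\low}{low}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}
\newtheorem{problem}{Problem}
\newtheorem{remark}{Remark}

\begin{document}

\title[Implicit invariant sets and the curse of dimensionality]{Robust controlled invariant sets: implicit representations and the curse of dimensionality}
\author{Claude}
\date{Autonomous unpublished manuscript}
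\maketitle

\begin{abstract}
An implicit representation describes a controlled invariant set as the projection of a simple set in a larger space. For linear systems without disturbances, $O(\log(1/\eps))$ inequalities approximate the maximal such set to accuracy $\eps$. We prove that disturbances restore the full curse of dimensionality. For every large $n$ we construct a linear system with $n$ states and $O(n)$ linear constraints for which every $\eps$-approximation of the maximal robust controlled invariant set needs an implicit representation of size $(1/\eps)^{\Omega(n)}$, whether it uses linear, second-order cone, or semidefinite constraints. For a second system, this size is needed to describe any nonempty invariant set, although one exists with margin $\eps$. The bounds are unconditional and hold for all $\eps$ below an absolute constant. Listing vertices matches them up to the constant in the exponent. The main tool converts positive semidefinite factorizations into sums of squares. It also shows that semidefinite lifts of the cut polytope have size $2^{\Omega(n)}$.
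\end{abstract}

\section{Introduction}

A Robust Controlled Invariant Set (RCIS) certifies that a system can satisfy its constraints forever, whatever the disturbance does. Safety filters and predictive controllers use such a set as a constraint in an optimization problem. They therefore need a description of it that a solver can handle, and the classical iteration \cite{Ber72} produces descriptions that grow quickly with the dimension.

Anevlavis, Liu, Ozay, and Tabuada \cite{ALOT21} address this difficulty by representing the set \emph{implicitly}, as the projection of a polytope in a space of states and input sequences. Without disturbances their method is complete. If there is an equilibrium in the interior of the safe set, it also reaches distance $\eps$ from the maximal invariant set with $O(\log(1/\eps))$ inequalities. With disturbances they prove a weak form of completeness and convergence to a subset of the Maximal RCIS, and they leave the remaining gap open. The underlying question is whether some better lift, perhaps using disturbance feedback or semidefinite constraints, gives a representation that is both small and complete.

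We answer this question in the negative, for all such lifts at once. There are absolute constants $c,\eps_0>0$ such that, in every large dimension $n$:

1) One system satisfies all the hypotheses of the convergence theorem of \cite{ALOT21}, yet for every $\eps\le\eps_0$ each set within distance $\eps$ of its Maximal RCIS has size at least $(1/\eps)^{cn}$ (Theorem~\ref{thm:approx}).

2) Another system has a nonempty RCIS, yet for every $\eps\le\eps_0$ each nonempty RCIS has size at least $(1/\eps)^{cn}$, even after the safe set is enlarged by $\eps$ (Theorem~\ref{thm:complete}).

Size counts inequalities, or the order of a linear matrix inequality. Auxiliary variables and equations are free. In both settings a polytope with $O(\eps^{-n})$ vertices suffices (Proposition~\ref{prop:upper}). In the worst case, then, lifting improves on an explicit description by at most a constant factor in the exponent. The systems have short descriptions and do not depend on $\eps$, and no assumption from complexity theory is used.

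The proof has three steps. We show that a small implicit representation forces certain functions on the Boolean cube to be close to low-degree sums of squares (Section~\ref{sec:sos}). We deduce that nonnegative polynomials of degree six, in a fixed number of variables, are costly to approximate (Section~\ref{sec:poly}). We then build systems whose states are polynomials and whose disturbances search for a point where the polynomial is negative (Section~\ref{sec:main}). The first step also gives new bounds outside control (Section~\ref{sec:applications}). Earlier work is discussed at the end, in Section~\ref{sec:literature}.

\textbf{Notation:} We write $[k]=\{1,\dots,k\}$, $\B$ for the unit ball of $\|\cdot\|_\infty$, and $\pi_n$ for the projection onto the first $n$ coordinates. Sums and differences of sets are in the sense of Minkowski. The Hausdorff distance $d(\cdot,\cdot)$ is taken in $\|\cdot\|_\infty$, so our lower bounds also hold for the Euclidean distance. The Frobenius norm is $\|\cdot\|_F$, and PSD means real symmetric positive semidefinite. For a polynomial $g$, the norms $\|g\|_1$ and $\|g\|_\infty$ are those of its vector of coefficients. The norm $\|\cdot\|_1$ is submultiplicative, and a polynomial $g$ of degree at most six is $6\|g\|_1$-Lipschitz on the unit cube with respect to $\|\cdot\|_\infty$. For $\zeta\in\{\pm1\}^k$ and $I\subseteq[k]$, put $\zeta^I=\prod_{i\in I}\zeta_i$.

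\section{Problem formulation}

We consider a discrete-time linear system
\begin{equation}\label{eq:sys}
\Sigma:\quad x^+=Ax+Bu+Ew,\qquad x\in\R^n,\quad u\in\R^m,\quad w\in W,
\end{equation}
and a safe set $S\subset\R^n\times\R^m$ of state-input pairs.

\begin{definition}[Robust Controlled Invariant Set]
A set $\C\subseteq\R^n$ is an \emph{RCIS within $S$} if for each $x\in\C$ there is an input $u$ with $(x,u)\in S$ and $Ax+Bu+EW\subseteq\C$. The union of all such sets is the \emph{Maximal RCIS} $\Cmax$.
\end{definition}

The next two assumptions are those of \cite{ALOT21}.

\begin{assumption}\label{as:basic}
The sets $S$ and $W$ are polytopes, and $A^\nu=0$ for some $\nu\ge1$.
\end{assumption}

Under this assumption $\Cmax$ is compact and convex. Put $\overline W=\sum_{i=0}^{\nu-1}A^iEW$.

\begin{assumption}\label{as:margin}
We have $0\in W$, and there is a pair with $x^*=Ax^*+Bu^*$ such that $(x^*+\overline W)\times\{u^*\}$ lies in the interior of $S$.
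\end{assumption}

\begin{definition}[Implicit representation and size]\label{def:size}
An \emph{implicit representation} of a set $\C\subseteq\R^n$ is an expression
\[
\C=\bigcup_{j=1}^J\pi_n\{(x,v)\in\mathcal A_j\mid L_j(x,v)\succeq0\},
\]
where $\mathcal A_j$ is an affine subspace of any finite dimension and $L_j$ is an affine map into the symmetric matrices of order $N_j$. Its size is $\sum_j(N_j+1)$. We write $\size(\C)$ for the least size of a representation, and $\size(\C)=\infty$ if there is none.
\end{definition}

\begin{remark}[What the definition covers]\label{rem:size}
The projection of a polyhedron with $N$ inequalities has size at most $N+1$, since $L_1$ may be diagonal. The same holds for the convex hull of $N$ points. Ellipsoidal, second-order cone, and sum-of-squares constraints are linear matrix inequalities, so they are included. So are the unions in the hierarchy of \cite{ALOT21}: a representation of order $N$ with $b$ binary variables has size at most $2^b(N+1)$. Affine images and intersections with affine subspaces do not increase size.
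\end{remark}

\begin{problem}[Approximation]\label{pr:approx}
Under Assumptions~\ref{as:basic} and~\ref{as:margin}, what size is needed for an RCIS within distance $\eps$ of $\Cmax$?
\end{problem}

\begin{problem}[Completeness]\label{pr:complete}
Under Assumption~\ref{as:basic}, suppose that there is a nonempty RCIS within $S$. What size is needed for a nonempty RCIS within $S+\eps\B$?
\end{problem}

When $W=\{0\}$, the answers are $O(\log(1/\eps))$ by \cite{ALOT21} and $O(1)$ by \cite{CD02}, since in the second case an equilibrium exists.

\section{Implicit representations and sums of squares}\label{sec:sos}

\subsection{Factorizations}
An implicit representation factors the values of valid inequalities through PSD matrices. The following form of this fact combines ideas of \cite{Yan91,GPT13,BDP15}. We prove it in the Appendix.

\begin{lemma}[Bounded factorization]\label{lem:factor}
Let $\size(\C)=N<\infty$. Take finitely many points $q_y\in\C$ and finitely many affine functions $\ell_\theta$ that are nonnegative on $\C$, and suppose that $\ell_\theta(q_y)\le M_0$ for all $\theta,y$. Then there are PSD matrices $U_\theta,V_y$ of a common order with
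\[
\ell_\theta(q_y)=\tr(U_\theta V_y),\qquad\|U_\theta\|_F\le N,\qquad\|V_y\|_F\le M_0.
\]
\end{lemma}

\subsection{Pseudo-expectations}
A function on $\{\pm1\}^k$ is shown to be far from the low-degree sums of squares by means of a linear functional.

\begin{definition}[Pseudo-expectation]
A \emph{pseudo-expectation of order $D$} is a linear functional $\pE$ on the real functions on $\{\pm1\}^k$ such that $\pE1=1$, $\pE g^2\ge0$ whenever $\deg g\le D$, and $\pE\zeta^I=0$ whenever $|I|>2D$.
\end{definition}

The last condition is only a normalization. If $|I|\le2D$, split $I$ into sets $I',I''$ of size at most $D$. Then $(\zeta^{I'}\pm\zeta^{I''})^2=2\pm2\zeta^I$. Hence
\begin{equation}\label{eq:pe}
|\pE\zeta^I|\le1\ \text{ for all }I,\qquad\text{and so}\qquad|\pE g|\le2^k\max|g|\ \text{ for all }g.
\end{equation}
If $0\le g\le1$ and $g$ depends on at most $D$ coordinates, then $0\le\pE g\le1$, because $g$ and $1-g$ are squares of functions of those coordinates.

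\subsection{A transfer theorem}
Let $X$ and $Y$ be probability spaces. A Markov kernel $K$ assigns to each $y\in Y$ a probability measure on $X$, and $(Kf)(y)$ is the mean of $f$ under that measure. Kernels act on matrix-valued functions entry by entry, and they preserve positive semidefiniteness. For such functions we write $\|U\|=(\E\|U\|_F^2)^{1/2}$.

\begin{definition}[Mixing pair]
Let $0<\gamma\le1$. Two kernels $K_+,K_-$ are \emph{$\gamma$-mixing} if, for all bounded measurable $f:X\to\R$,
\[
\|K_\pm f\|\le2\|f\|,\qquad\|K_+f-K_-f\|\le\gamma\|f\|.
\]
For $\zeta\in\{\pm1\}^k$, the kernel $K_\zeta$ from $X^k$ to $Y^k$ applies $K_{\zeta_i}$ to the $i$-th variable.
\end{definition}

By Fubini's theorem, these bounds persist when $K_\pm$ acts on one variable of a matrix-valued function of several variables. We also need an inequality of Powers--St{\o}rmer type \cite{PS70,And88}.

\begin{lemma}\label{lem:ps}
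If $P$ and $Q$ are PSD, then $\|(P^{1/2}-Q^{1/2})^2\|_F\le\|P-Q\|_F$.
\end{lemma}
\begin{proof}
Put $H=P^{1/2}-Q^{1/2}$ and $T=P^{1/2}+Q^{1/2}$, so that $P-Q=(HT+TH)/2$. Choose an orthonormal basis in which $H$ is diagonal. As $T\succeq\pm H$, we have $T_{ii}\ge|H_{ii}|$. The diagonal entries of $P-Q$ are $H_{ii}T_{ii}$, so $\|P-Q\|_F^2\ge\sum_iH_{ii}^4=\|H^2\|_F^2$.
\end{proof}

\begin{theorem}[Transfer to sums of squares]\label{thm:transfer}
Let $K_+,K_-$ be $\gamma$-mixing. Let $U$ on $X^k$ and $V$ on $Y^k$ be bounded measurable functions whose values are PSD matrices of the same order. Define
\[
h(\zeta)=\E_y\tr\big(V(y)\,(K_\zeta U)(y)\big),\qquad\zeta\in\{\pm1\}^k.
\]
Then every pseudo-expectation of order $D$ satisfies
\[
\pE h\ge-5^k\gamma^{D/2}\,\|U\|\,\|V\|.
\]
\end{theorem}
\begin{proof}
We apply the kernels one at a time. Each step doubles the order of the matrices and moves the dependence on one sign $\zeta_i$ into a small constant factor.

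Set $U_0=U$. Suppose that $U_{i-1}$ is a bounded PSD-valued function of $(y_1,\dots,y_{i-1},\theta_i,\dots,\theta_k)\in Y^{i-1}\times X^{k-i+1}$. Let $P_\pm$ be the result of applying $K_\pm$ to its variable $\theta_i$. Define, pointwise,
\[
F=\frac{P_+^{1/2}+P_-^{1/2}}2,\qquad H=\frac{P_+^{1/2}-P_-^{1/2}}2,\qquad Z=\begin{bmatrix}F&\gamma^{-1/2}H\end{bmatrix},\qquad U_i=Z^\top Z.
\]
With $J_i=\begin{bmatrix}I&\gamma^{1/2}\zeta_iI\end{bmatrix}^\top$ we have $ZJ_i=F+\zeta_iH=P_{\zeta_i}^{1/2}$. Therefore
\begin{equation}\label{eq:step}
P_{\zeta_i}=J_i^\top U_iJ_i.
\end{equation}
Note that $U_i$ does not depend on $\zeta$, while $J_i$ depends on nothing but $\zeta_i$.

Next we bound $U_i$. Since $F^2+H^2=(P_++P_-)/2$, we have $0\preceq F^2\preceq(P_++P_-)/2$. By Lemma~\ref{lem:ps},
\[
\|U_i\|_F=\|ZZ^\top\|_F=\|F^2+\gamma^{-1}H^2\|_F\le\tfrac12\|P_++P_-\|_F+\tfrac1{4\gamma}\|P_+-P_-\|_F.
\]
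Taking $L^2$ norms and using the mixing property gives $\|U_i\|\le\frac94\|U_{i-1}\|$.

The kernels are linear, so they commute with multiplication by the constant matrices $J_i$. Iterating \eqref{eq:step} yields $K_\zeta U=J^\top U_kJ$ with $J=J_k\cdots J_1$. The matrix $J$ is a block column indexed by the sets $I\subseteq[k]$, and its block $I$ is $\gamma^{|I|/2}\zeta^I$ times the identity. Let $U_k^{I,I'}$ be the corresponding blocks of $U_k$, and put $\Gamma_{I,I'}=\E_y\tr(VU_k^{I,I'})$. Then
\[
h(\zeta)=\sum_{I,I'\subseteq[k]}\gamma^{(|I|+|I'|)/2}\,\Gamma_{I,I'}\,\zeta^I\zeta^{I'}.
\]
The matrix $\Gamma$ is PSD, because $V$ is PSD and so is $\sum_{I,I'}a_Ia_{I'}U_k^{I,I'}$ for every real vector $a$. The terms with $|I|,|I'|\le D$ thus form a sum of squares of functions of degree at most $D$, on which $\pE$ is nonnegative. By \eqref{eq:pe} and the Cauchy--Schwarz inequality, the other terms contribute in absolute value at most
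\[
\gamma^{D/2}\sum_{I,I'}|\Gamma_{I,I'}|\le\gamma^{D/2}\|V\|\sum_{I,I'}\|U_k^{I,I'}\|\le\gamma^{D/2}\,2^k\,\|V\|\,\|U_k\|.
\]
Since $\|U_k\|\le(9/4)^k\|U\|$, the claim follows.
\end{proof}

\section{A lower bound for nonnegative polynomials}\label{sec:poly}

To obtain a bound for a fixed system as $\eps\to0$, we need $\gamma\to0$ with a fixed number of variables. Averages along two nearby parallel lines achieve this.

\subsection{Parallel lines}
Let $X=[0,1]^2$ and $Y=[0,\frac12]\times[\frac18,\frac38]$ carry the uniform probability measures. For $0<\delta\le1/225$, define
\begin{equation}\label{eq:kernels}
(K_\pm f)(s,t)=\int_0^1f(a,\,sa+t\pm\delta)\,da.
\end{equation}
All the points in this integral lie in $X$.

\begin{lemma}\label{lem:lines}
The kernels \eqref{eq:kernels} are $\gamma$-mixing with $\gamma=15\sqrt\delta$.
\end{lemma}
\begin{proof}
Extend $f$ by zero to $\R^2$. The measure on $Y$ has density $8$. Applying Jensen's inequality, and integrating over $t\in\R$ and $s\in[0,\frac12]$, gives $\|K_\pm f\|^2\le4\|f\|^2$.

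Let $\hat f(a,\xi)=\int f(a,b)e^{-2\pi ib\xi}\,db$. The Fourier transform in $t$ of $K_+f-K_-f$ is
\[
2i\sin(2\pi\delta\xi)\int\hat f(a,\xi)\,e^{2\pi isa\xi}\,da.
\]
By Plancherel's theorem in $a$, the integral of its squared modulus over $s\in\R$ equals
\[
\frac{4\sin^2(2\pi\delta\xi)}{|\xi|}\int|\hat f(a,\xi)|^2\,da\le8\pi\delta\int|\hat f(a,\xi)|^2\,da.
\]
Integrating over $\xi$ yields $\|K_+f-K_-f\|^2\le64\pi\delta\|f\|^2\le225\,\delta\|f\|^2$.
\end{proof}

\subsection{A family of nonnegative polynomials}
We use the following published result on random parity equations.

\begin{theorem}[Grigoriev \cite{Gri01a}, Schoenebeck \cite{Sch08}]\label{thm:xor}
There are constants $\alpha,\Delta>0$ with the following property. For every large $k$ there is a nonempty list of at most $\Delta k$ equations $\zeta^e=\sigma_e$, where $e\subseteq[k]$, $|e|=3$, and $\sigma_e\in\{\pm1\}$, such that:
\begin{enumerate}
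\item every $\zeta\in\{\pm1\}^k$ violates at least a quarter of the equations;
\item some pseudo-expectation of order $D\ge\alpha k$ satisfies $\pE\zeta^e=\sigma_e$ for all of them.
\end{enumerate}
\end{theorem}

Fix such a list, and write $\avg_e$ for the average over it. Introduce the variables
\[
\theta=(a_1,b_1,\dots,a_k,b_k)\in\R^{2k},\qquad y=(s_1,t_1,\dots,s_k,t_k,\delta)\in\R^{2k+1},
\]
and put $z_i=b_i-s_ia_i-t_i$. Define
\begin{equation}\label{eq:G}
G_e=\frac1{800}\Big[\Big(\delta^3-\sigma_e\prod_{i\in e}z_i\Big)^2-\frac{\delta^6}4\Big],\qquad G=\avg_eG_e.
\end{equation}
The polynomial $G_e$ involves six coordinates $\theta_e$ of $\theta$ and seven coordinates $y_e$ of $y$. It has degree at most six in each of these two groups. Since $\|z_i\|_1=3$, we have $\|G_e\|_1\le(28^2+1)/800\le1$.

\begin{lemma}\label{lem:nonneg}
If $\delta\ge0$, then $G(\theta,y)\ge0$ for all values of the other variables.
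\end{lemma}
\begin{proof}
Choose signs $\zeta_i$ with $\zeta_iz_i\ge0$. If $\zeta$ violates equation $e$, then $\sigma_e\prod_{i\in e}z_i\le0$, so the square in \eqref{eq:G} is at least $\delta^6$. This happens for at least a quarter of the equations.
\end{proof}

Let $\mathcal P$ be the space of polynomials in $\theta$ of degree at most six. The next result says that a set of nearly nonnegative polynomials that nearly contains every $G(\cdot,y)$ has large size.

\begin{proposition}\label{prop:poly}
There are absolute constants $\eta_0,k_0>0$ such that the following holds for $k\ge k_0$ and $0<\eta\le\eta_0$. Suppose that $\mathcal D\subseteq\mathcal P$ satisfies:
\begin{enumerate}
\item[(a)] $q(\theta)\ge-\eta$ for all $q\in\mathcal D$ and $\theta\in[0,1]^{2k}$;
\item[(b)] for every $y\in[0,1]^{2k+1}$ there is $q_y\in\mathcal D$ with $\|q_y-G(\cdot,y)\|_1\le\eta$.
\end{enumerate}
Then $\size(\mathcal D)\ge(1/\eta)^{\alpha k/100}$.
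\end{proposition}
\begin{proof}
Let $N=\size(\mathcal D)<\infty$. Fix $\delta$ by $\delta^6=12800\,\eta$ and use the kernels \eqref{eq:kernels}. For small $\eta$ they are $\gamma$-mixing with $\gamma\le\eta^{1/24}$. We regard $\theta$ as a point of $X^k$ and, with $\delta$ fixed, $y$ as a point of $Y^k$.

Let $\hat\theta$ and $\hat y$ be the roundings of $\theta$ and $y$ to fine finite grids in $X^k$ and $Y^k$, and put
\[
M(\theta,y)=q_{\hat y}(\hat\theta)+\eta.
\]
The affine functions $q\mapsto q(\hat\theta)+\eta$ are nonnegative on $\mathcal D$ by (a), and $M\le1+2\eta\le2$ by (b). Lemma~\ref{lem:factor} gives PSD-valued step functions with $M(\theta,y)=\tr(U(\theta)V(y))$ and $\|U\|\|V\|\le2N$. Let $\pE$ be as in Theorem~\ref{thm:xor}. By Theorem~\ref{thm:transfer}, the function $h(\zeta)=\E_y\,(K_\zeta M(\cdot,y))(y)$ satisfies
\begin{equation}\label{eq:lower}
\pE h\ge-2N\,5^k\gamma^{D/2}.
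\end{equation}

To bound $\pE h$ from above, write
\[
M(\theta,y)=G(\theta,y)+\eta+g_y(\theta)+\mathrm{err}(\theta,y),\qquad g_y=q_{\hat y}-G(\cdot,\hat y).
\]
We treat the four terms in turn.

Under the measure that $K_\zeta$ assigns to $y$, we have $z_i=\delta\zeta_i$ for every $i$. The first term therefore contributes
\[
\frac{\delta^6}{800}\,\pE\Big[\avg_e(2-2\sigma_e\zeta^e)-\frac14\Big]=-\frac{\delta^6}{3200}=-4\eta.
\]
The second term contributes $\eta$.

For a monomial $\mu$ in $\mathcal P$, the function $\zeta\mapsto(K_\zeta\mu)(y)$ takes values in $[0,1]$ and depends on at most six coordinates. As $D\ge6$, its pseudo-expectation lies in $[0,1]$. Since $\|g_y\|_1\le\eta$, the third term contributes at most $\eta$.

Finally, $\mathrm{err}=q_{\hat y}(\hat\theta)-q_{\hat y}(\theta)+G(\theta,\hat y)-G(\theta,y)$ is at most $18$ times the mesh in absolute value, because $\|q_{\hat y}\|_1\le2$. We choose the grids so that this is at most $2^{-k}\eta$. By \eqref{eq:pe}, the fourth term contributes at most $\eta$.

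Hence $\pE h\le-\eta$, and \eqref{eq:lower} gives $N\ge\frac\eta2\,5^{-k}\eta^{-\alpha k/48}$. For small $\eta$ and large $k$, both $\eta/2$ and $5^{-k}$ are at least $\eta^{\alpha k/200}$. Since $\frac1{48}-\frac1{100}>\frac1{100}$, the bound follows.
\end{proof}

\section{Lower bounds for robust controlled invariant sets}\label{sec:main}

\subsection{Disturbances that subdivide a cube}
In both constructions $A=0$ and $W$ is a unit cube. The state consists of polynomial coefficients and a register $r$ that stores the last disturbance, $r^+=w$. The input sets the next coefficients. The register supplies binary digits, and the safe set ties the next polynomial to the restriction of the current one to the corresponding subcube.

To express this with linear inequalities, let $\omega\in\{0,1\}^j$ and define
\[
d_\omega(r)=\sum_{i=1}^j\big(\omega_i(1-r_i)+(1-\omega_i)r_i\big).
\]
This affine function is nonnegative on $[0,1]^j$, vanishes at $\omega$, and is at least $1$ at every other vertex. Adding a large multiple of it to a constraint switches the constraint off at those other vertices.

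It suffices to check invariance at the vertices. Indeed, let $\mathcal K$ be a convex set of coefficient vectors. Suppose that, for each point of $\mathcal K$ and each vertex $r$ of $W$, some input respects $S$ and keeps the coefficients in $\mathcal K$. Taking convex combinations of these inputs shows that $\mathcal K\times W$ is an RCIS.

Both systems will have $O(k)$ states. For a prescribed $n$, we take the largest $k$ that fits and add states with $x_i^+=0$ and $|x_i|\le1$. Then $k\ge c_1n$ for an absolute constant $c_1>0$. The added states play no further role.

\subsection{Approximating the Maximal RCIS}
We first answer Problem~\ref{pr:approx}.

\begin{theorem}[Approximation needs exponential size]\label{thm:approx}
There are absolute constants $c,\eps_0,n_0>0$ with the following property. For every $n\ge n_0$ there are a system \eqref{eq:sys} with $n$ states and a safe set, satisfying Assumptions~\ref{as:basic} and~\ref{as:margin}, such that for all $0<\eps\le\eps_0$ and all $\C\subseteq\R^n$,
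\[
d(\C,\Cmax)\le\eps\quad\Longrightarrow\quad\size(\C)\ge(1/\eps)^{cn}.
\]
The system has $O(n)$ inputs and disturbances, and $S$ is given by $O(n)$ inequalities whose coefficients are rationals with $O(\log n)$ bits.
\end{theorem}
\begin{proof}
\emph{Step 1: the system.} Let $\mathcal Q$ be the space of polynomials of degree at most six in six variables. It has $923$ nonconstant monomials. For $g\in\mathcal Q$ and $\omega\in\{0,1\}^6$, put
\[
(T_\omega g)(\theta)=g\Big(\frac{\theta+\omega}2\Big),\qquad\low(g)=g(0)-1000\,\|g-g(0)\|_\infty.
\]
Then $-1000\|g\|_1\le\low(g)\le\min_{[0,1]^6}g$, and a lower bound on $\low(g)$ is a system of $1846$ linear inequalities. Let $\rho=64/63$. We have
\begin{equation}\label{eq:contract}
\|T_\omega g\|_1\le\|g\|_1,\qquad\|T_\omega g-(T_\omega g)(0)\|_1\le\rho^{-1}\|g\|_1.
\end{equation}
It is enough to check this for a monomial. Its image either has norm at most $1/2$, or has norm $1$ and constant term at least $2^{-6}$.

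The state is $x=(\beta,(p_e)_e,r)$. Here $\beta\in\R$, each $p_e\in\mathcal Q$ has zero constant term, and $r\in\R^{2k}$ has one entry for each coordinate of $\theta$. We write $r_e$ for the six entries that correspond to $\theta_e$. The state encodes the polynomial
\[
q(\theta)=\beta+\avg_ep_e(\theta_e).
\]
The input consists of $u_0\in\R$ and one $u_e\in\mathcal Q$ for each equation. The dynamics are
\[
\beta^+=u_0,\qquad p_e^+=u_e-u_e(0),\qquad r^+=w\in W=[0,1]^{2k}.
\]
The safe set consists of the pairs $(x,u)\in2\B$ with
\begin{align}
&\beta\ge0,\qquad u_0\le\rho\beta+\avg_eu_e(0),\label{eq:S1}\\
&\low(\rho T_\omega p_e-u_e)+3000\,d_\omega(r_e)\ge0\qquad\text{for all }e\text{ and all }\omega\in\{0,1\}^6.\label{eq:S2}
\end{align}
Assumption~\ref{as:basic} holds. For Assumption~\ref{as:margin}, take $\beta=u_0=1$, $p_e=0$, $r=0$, and let each $u_e$ be the constant $-1/128$. This is an equilibrium for $w=0$. All the inequalities are strict there, and they remain strict when $r$ ranges over $W$.

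\emph{Step 2: nonnegative polynomials are safe.} Let $\mathcal K$ be the set of $(\beta,(p_e)_e)$ such that $0\le\beta\le1$, $\|p_e\|_1\le1$ for all $e$, and $q\ge0$ on $[0,1]^{2k}$. Given a point of $\mathcal K$ and a vertex $r$, choose
\[
u_e=\rho T_{r_e}p_e,\qquad u_0=\min\{1,\rho q(r/2)\}.
\]
Then $(x,u)\in2\B$ and \eqref{eq:S1} holds. So does \eqref{eq:S2}: its left side is zero if $\omega=r_e$, and otherwise we use $\|\rho T_\omega p_e-u_e\|_1\le2\rho\le3$. By \eqref{eq:contract}, $\|p_e^+\|_1\le1$. The next polynomial either equals $\rho q((\theta+r)/2)$ or has constant term $1$. In both cases it is nonnegative on the cube. Thus $\mathcal K\times W\subseteq\Cmax$.

\emph{Step 3: safe states encode nonnegative polynomials.} Let $(x,u)\in S$. By \eqref{eq:S1} and \eqref{eq:S2}, for all $\theta\in[0,1]^{2k}$ and $\omega\in\{0,1\}^{2k}$,
\begin{equation}\label{eq:descent}
q^+(\theta)\le\rho\beta+\avg_eu_e(\theta_e)\le\rho\,q\Big(\frac{\theta+\omega}2\Big)+3000\avg_ed_{\omega_e}(r_e).
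\end{equation}
Start at $x\in\Cmax$ and apply inputs that respect $S$ and keep the state in $\Cmax$. Let $q_1,q_2,\dots$ be the polynomials at times $1,2,\dots$. The polynomial $q_1$ does not depend on the disturbances, and these may set the register at times $1,\dots,\tau$ to arbitrary vertices $\omega^1,\dots,\omega^\tau$. Repeated use of \eqref{eq:descent} then gives
\[
0\le q_{\tau+1}(0)\le\rho^\tau q_1\Big(\sum_{j=1}^\tau2^{-j}\omega^j\Big).
\]
Dyadic points are dense, so $q_1\ge0$ on the cube. Now apply \eqref{eq:descent} at time $0$ with $\omega=0$. It shows that the linear map $\Pi:\R^n\to\mathcal P$ defined by
\[
(\Pi x)(\theta)=64\Big[q(\theta/2)+\frac{3000}\rho\avg_ed_0(r_e)\Big]
\]
sends each $x\in\Cmax$ to a polynomial that is nonnegative on the cube. Moreover, $\|\Pi x\|_1\le L\|x\|_\infty$ with $L=64(1+923+18000)$.

\emph{Step 4: the bound.} Let $y\in[0,1]^{2k+1}$. The polynomial $G_e(2\theta,y)/64$ in $\theta$ has norm at most $1$. Let $p_e$ be its nonconstant part, and let $\beta=G(0,y)/64$ and $r=0$. By Lemma~\ref{lem:nonneg} and Step 2, this state belongs to $\Cmax$. Its image under $\Pi$ is $G(\cdot,y)$.

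Therefore, if $d(\C,\Cmax)\le\eps$, the set $\mathcal D=\Pi\C$ satisfies (a) and (b) of Proposition~\ref{prop:poly} with $\eta=L\eps$. For small $\eps$ we have $\eta\le\sqrt\eps$, and hence $\size(\C)\ge\size(\mathcal D)\ge(1/\eps)^{\alpha k/200}$.
\end{proof}

\begin{remark}[The gap left by the closed-form method]
Under Assumptions~\ref{as:basic} and~\ref{as:margin}, the sets of \cite{ALOT21} reach distance $\eps$ from a limit $\C_{outer,\nu}\subseteq\Cmax$ with size $O(\log(1/\eps))$. For the system above, this limit must therefore differ from $\Cmax$. More importantly, no change in the parameterization of the inputs can close the gap and keep the size polylogarithmic in $1/\eps$. Letting $\eps\to0$ also shows that $\Cmax$ has no exact implicit representation.
\end{remark}

\subsection{Finding any nonempty RCIS}
We now answer Problem~\ref{pr:complete}. Here the disturbance also generates the polynomials $G(\cdot,y)$, so that no invariant set can avoid them.

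\begin{theorem}[Completeness needs exponential size]\label{thm:complete}
There are absolute constants $c,\eps_0,n_0>0$ with the following property. For every $n\ge n_0$ there are a system \eqref{eq:sys} with $n$ states and a safe set $S$, satisfying Assumption~\ref{as:basic}, such that:
\begin{enumerate}
\item there is a nonempty RCIS within $S$;
\item for all $0<\eps\le\eps_0$, every nonempty RCIS $\C$ within $S+\eps\B$ satisfies $\size(\C)\ge(1/\eps)^{cn}$.
\end{enumerate}
The bounds on the data are the same as in Theorem~\ref{thm:approx}.
\end{theorem}
\begin{proof}
\emph{Step 1: the system.} Let $\mathcal Q'$ be the space of polynomials in $(\theta_e,y_e)$ of degree at most six in each of the two groups. Its dimension is an absolute constant. The state is $((p_e)_e,r)$, the input is $(u_e)_e$, and $p_e,u_e\in\mathcal Q'$. The dynamics are
\[
p_e^+=u_e,\qquad r^+=w\in W=[0,1]^{4k+3}.
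\]
The state encodes $p(\theta,y)=\avg_ep_e(\theta_e,y_e)$. The register has one digit for each coordinate of $(\theta,y)$, and two more entries that select an operation. Let $r_e$ consist of these two entries and the thirteen digits of $(\theta_e,y_e)$. For $\omega\in\{0,1\}^{15}$, define an affine map $T_{e,\omega}$ on $\mathcal Q'$ according to the two selecting entries:
\begin{itemize}
\item $(1,0)$ or $(1,1)$, a \emph{reset}: return $G_e$;
\item $(0,0)$, a \emph{$y$-step}: replace each coordinate $v$ of $y_e$ by $(v+\omega_v)/2$;
\item $(0,1)$, a \emph{$\theta$-step}: do the same for the coordinates of $\theta_e$.
\end{itemize}
Each of these maps is nonexpansive for $\|\cdot\|_1$ and sends the unit ball of this norm into itself. The safe set consists of the pairs $(x,u)\in\B$ with
\[
p(0,0)\ge0,\qquad\|u_e-T_{e,\omega}p_e\|_\infty\le2\,d_\omega(r_e)\quad\text{for all }e\text{ and }\omega.
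\]
Let $\mathcal K$ be defined by $\|p_e\|_1\le1$ for all $e$ and $p\ge0$ on $[0,1]^{4k+1}$. At a vertex $r$, the input $u_e=T_{e,r_e}p_e$ respects $S$. It keeps the coefficients in $\mathcal K$, by Lemma~\ref{lem:nonneg} in the case of a reset. Hence $\mathcal K\times W$ is an RCIS, which proves (1).

\emph{Step 2: the relaxed constraints.} Let $(x,u)\in S+\eps\B$, and suppose that $r$ is a vertex of $W$. Take $(x',u')\in S$ within distance $\eps$ of $(x,u)$. Then $d_{r_e}(r'_e)\le15\eps$. With $L=32\dim\mathcal Q'$, it follows that
\begin{equation}\label{eq:relaxed}
\|u_e-T_{e,r_e}p_e\|_1\le L\eps,\qquad\|p_e\|_1\le L,\qquad p(0,0)\ge-\eps.
\end{equation}
By nonexpansiveness, the error in each $p_e$ after $j$ operations is at most $jL\eps$.

Let $\C$ be a nonempty RCIS within $S+\eps\B$. Below we always apply inputs that respect $S+\eps\B$ and keep the state in $\C$. The vertex $r=0$ prescribes a $y$-step with zero digits, which leaves $p(\cdot,0)$ unchanged. Define
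\[
\mathcal D=\{p(\cdot,0)\mid((p_e)_e,0)\in\C\}\subseteq\mathcal P.
\]
By Remark~\ref{rem:size}, $\size(\mathcal D)\le\size(\C)$. Put $\tau=\lceil\log_2(1/\eps)\rceil$ and $\eta=(\tau+8)L\eps$. We verify the hypotheses of Proposition~\ref{prop:poly}.

\emph{Step 3: hypothesis (a).} Start at $((p_e)_e,0)\in\C$. Given $\bar\theta\in[0,1]^{2k}$, choose a point $\hat\theta$ with $\tau$ binary digits within distance $2^{-\tau}$ of it. Let the disturbance follow the initial $y$-step by $\tau$ $\theta$-steps with these digits. The resulting polynomial is within $(\tau+1)L\eps$ of $p(\hat\theta+2^{-\tau}\theta,y/2)$, and its value at the origin is at least $-\eps$. Hence
\[
p(\bar\theta,0)\ge-\eps-(\tau+1)L\eps-6L\,2^{-\tau}\ge-\eta.
\]

\emph{Step 4: hypothesis (b).} Start anywhere in $\C$. Given $\bar y\in[0,1]^{2k+1}$, choose $\hat y$ with $\tau$ binary digits within distance $2^{-\tau}$ of it. Let the disturbance prescribe a reset, then $\tau$ $y$-steps with these digits, and then $r=0$. We reach a state of $\C$ whose register is zero and whose polynomial $p$ is within $(\tau+1)L\eps$ of $G(\theta,\hat y+2^{-\tau}y)$. Thus $p(\cdot,0)\in\mathcal D$ and
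\[
\|p(\cdot,0)-G(\cdot,\bar y)\|_1\le(\tau+1)L\eps+6\cdot2^{-\tau}\le\eta.
\]

For small $\eps$ we have $\eta\le\sqrt\eps$. Proposition~\ref{prop:poly} gives $\size(\C)\ge(1/\eps)^{\alpha k/200}$.
\end{proof}

\begin{corollary}\label{cor:incomplete}
There is a fixed margin $\eps_0>0$ for which the following holds. Any method that returns a nonempty implicit RCIS within $S+\eps_0\B$, whenever one exists within $S$, must return a representation of size $2^{\Omega(n)}$ on some instances with $n$ states and $O(n)$ constraints. This holds regardless of its running time.
\end{corollary}

\section{Tightness of the bounds}

Explicit polytopes attain the order of both exponents. Approximation arguments of this kind are classical \cite{Bla94,RT17}, and we give the short version that we need.

\begin{proposition}[Explicit upper bounds]\label{prop:upper}
Let Assumption~\ref{as:basic} hold and let $\Cmax\ne\emptyset$. There is a constant $C$, depending on the system, such that for $0<\eps\le1$:
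\begin{enumerate}
\item some polytope with at most $(C/\eps)^n$ vertices is a nonempty RCIS within $S+\eps\B$;
\item under Assumption~\ref{as:margin}, some polytope with at most $(C/\eps)^n$ vertices is an RCIS within $S$ at distance at most $\eps$ from $\Cmax$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\C$ be a nonempty compact convex RCIS within $S$. Put $Z=\sum_{i=0}^{\nu-1}A^i\B$, so that $AZ+\B=Z$. Choose $\kappa$ with $Z\subseteq\kappa\B$, and let $h=\eps/\kappa$. Let $P$ be the convex hull of a maximal $h$-separated subset of $\C+hZ$. By a volume bound it has at most $(C/\eps)^n$ vertices. Moreover,
\[
\C+hAZ+h\B=\C+hZ\subseteq P+h\B.
\]
Comparing support functions gives $\C\subseteq\C+hAZ\subseteq P$. A point of $P$ has the form $x+hz$ with $x\in\C$ and $z\in Z$. Apply to it an input that keeps $x$ in $\C$. The state-input pair lies in $S+\eps\B$, and all successors lie in $\C+hAZ\subseteq P$. This proves (1).

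For (2), choose $\mu>0$ with $((x^*+\overline W)\times\{u^*\})+\mu\B\subseteq S$. The constant input $u^*$ keeps $x^*+\overline W$ invariant. For $0<t\le1$, the set
\[
\C_t=(1-t)\Cmax+t(x^*+\overline W)
\]
is therefore an RCIS within $S-t\mu\B$. The first part, applied with margin $t\mu$, gives a polytopic RCIS $P$ within $S$ that contains $\C_t$. Hence $d(P,\Cmax)\le t\operatorname{diam}\Cmax$, and we take $t$ proportional to $\eps$.
\end{proof}

The constant $C$ depends only on $\kappa$, $\mu$, and the radius of $S$. For the systems of Section~\ref{sec:main} these can be taken independent of $n$. The least possible size is thus $(1/\eps)^{\Theta(n)}$ in both theorems, uniformly in $n$ and in small $\eps$.

\begin{remark}[Limits of the results]
The theorems concern the worst case, and the constants that the proofs give are far too small to matter in practice. The constructions use mixed state-input constraints and a disturbance whose dimension grows with $n$. We do not know whether the exponent stays linear in $n$, uniformly in $\eps$, for a scalar disturbance. Nonconvex descriptions outside Definition~\ref{def:size} are not covered, and for mixed-integer ones only the product in Remark~\ref{rem:size} is bounded.
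\end{remark}

\section{Applications outside control}\label{sec:applications}

Scheiderer \cite{Sch18} proved that the cone of nonnegative polynomials of a given degree has, in general, no semidefinite representation. Proposition~\ref{prop:poly} and Lemma~\ref{lem:nonneg} give a quantitative counterpart, valid for a fixed number of variables.

\begin{corollary}[Nonnegative polynomials]
Let $k\ge k_0$ and $0<\eta\le\eta_0$. Consider the polynomials $q$ of degree at most six in $2k$ variables that are nonnegative on $\R^{2k}$ and satisfy $\|q\|_1\le1$. Every set within Hausdorff distance $\eta$ of this set, in the norm $\|\cdot\|_1$, has size at least $(1/\eta)^{\alpha k/100}$.
\end{corollary}

The cut polytope is $\mathrm{CUT}_n=\operatorname{conv}\{xx^\top\mid x\in\{\pm1\}^n\}$. Its size is at most $2^n+1$. The best lower bound for semidefinite lifts that we know of is $2^{\Omega(n^{2/13})}$ \cite{LRS15}.

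\begin{corollary}[Cut polytope]
We have $\size(\mathrm{CUT}_n)=2^{\Theta(n)}$.
\end{corollary}
\begin{proof}
We use the following result of Grigoriev \cite{Gri01b} and Laurent \cite{Lau03}: for odd $k\ge3$, there is a pseudo-expectation of order $(k-1)/2$ with $\pE(\sum_i\zeta_i)^2=0$.

Let $b$ be a large constant. By projection, we may assume that $n=kb$ with $k$ odd. Give $X=\{\pm1\}^b$ and $Y=[b]$ the uniform measures, and let $(K_\pm f)(j)=\E[f(x)\mid x_j=\pm1]$. Jensen's inequality gives $\|K_\pm f\|\le\sqrt2\|f\|$. Since $(K_+f-K_-f)(j)=2\E[f(x)x_j]$, Bessel's inequality shows that the pair is $\gamma$-mixing with $\gamma=2/\sqrt b$.

For $x\in X^k$ and $y\in Y^k$, put $M(x,y)=(\sum_ix_{i,y_i})^2-1$. This is an affine function of $xx^\top$, and it takes values in $[0,k^2]$ because $k$ is odd. Let $N=\size(\mathrm{CUT}_n)$. Lemma~\ref{lem:factor} gives $M(x,y)=\tr(U(x)V(y))$ with $\|U\|\|V\|\le Nk^2$. In Theorem~\ref{thm:transfer} we then have $h(\zeta)=(\sum_i\zeta_i)^2-1$, so $\pE h=-1$. It follows that
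\[
1\le5^k\gamma^{(k-1)/4}Nk^2.
\]
Choosing $b$ so that $\gamma\le10^{-8}$ yields $N\ge2^k/k^2$.
\end{proof}

\section{Related literature}\label{sec:literature}

The closest work in control is \cite{ALOT21}, from which we take the setting, the assumptions, and the question. Implicit invariant sets also appear in \cite{FA17,WO20}. Parameterizations by disturbance feedback \cite{RKMK07} and by finite automata \cite{LAOT21} give further lifted descriptions, and Definition~\ref{def:size} covers all lifted polyhedra of this kind. Rungger and Tabuada \cite{RT17} compute invariant sets for constraints relaxed by an arbitrarily small amount, as in Problem~\ref{pr:complete}. Liu and Ozay \cite{LO22} show that, under an interiority condition, backward reachable sets converge to $\Cmax$ exponentially fast in the number of steps, also with disturbances. Theorem~\ref{thm:approx} shows that fast convergence of the iterates cannot in general be turned into a short description.

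Earlier negative results in control are of a different nature. Villanueva and Houska \cite{VH26} prove that deciding whether a polytope given by inequalities is controlled invariant is coNP-complete. This concerns computation time, and it leaves open whether small representations exist. Chow and Tsitsiklis \cite{CT89} establish the curse of dimensionality for dynamic programming with general Lipschitz data that are accessed through an oracle. Our systems are linear and fully specified. Ahmadi and Jungers \cite{AJ16} show that Lyapunov functions from several standard families may need unbounded complexity for switched linear systems. Our bounds allow arbitrary lifts and give the order of the exponent.

The link between lifts and factorizations is due to Yannakakis \cite{Yan91} for polyhedra, and to \cite{GPT13,FMPTW15} for semidefinite lifts. The rescaling in Lemma~\ref{lem:factor} is a variant of the one in \cite{BDP15}. Deriving size bounds from degree bounds, by hiding each Boolean variable in a small two-party function, is an established strategy. It was developed for linear programs in \cite{CLRS16,GLMWZ16,KMR17}, and for semidefinite programs by Lee, Raghavendra, and Steurer \cite{LRS15}, whose use of pseudo-expectations we follow. The spectral estimates that make this strategy work go back to the pattern matrix method \cite{She11}. G\"o\"os, Jain, and Watson \cite{GJW18} used parity equations to obtain a bound $2^{\Omega(n/\log n)}$ for linear lifts of explicit polytopes.

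The bound of \cite{LRS15} grows with the number of variables of the polytope, so it says nothing about $\eps\to0$ in a fixed dimension. Theorem~\ref{thm:transfer} asks only for a spectral condition and loses only a factor $5^k$. To our knowledge, this theorem and its proof by successive square roots are new. Lemma~\ref{lem:lines} is the familiar smoothing property of the Radon transform, and matrices built from inner products in a fixed dimension were used for discrepancy bounds in \cite{HHL20}. Finally, the Euclidean ball has polyhedral lifts of size $O(n\log(1/\eps))$ \cite{BN01}, so curvature of the boundary alone does not explain our bounds.

\section{Appendix}
\subsection{Proof of Lemma~\ref{lem:factor}}
Consider one nonempty piece $\mathcal Z=\{z\in\mathcal A_j\mid L_j(z)\succeq0\}$ of a representation of least size. Let $z_0$ be a point of its relative interior, and let $\mathcal R$ be the range of $L_j(z_0)$. For each $z\in\mathcal Z$, the point $z_0$ is a proper convex combination of $z$ and another point of $\mathcal Z$. Hence the range of $L_j(z)$ lies in $\mathcal R$, and the same holds on the affine hull of $\mathcal Z$. Let $L'_j$ be the compression of $L_j$ to $\mathcal R$. Within that affine hull, $\mathcal Z$ is defined by $L'_j\succeq0$, and $L'_j(z_0)\succ0$. By semidefinite duality under Slater's condition,
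\[
\ell_\theta(\pi_nz)=\tr(U_{\theta,j}L'_j(z))+a_{\theta,j}\qquad\text{for all }z\in\mathcal Z,
\]
with $U_{\theta,j}\succeq0$ and $a_{\theta,j}\ge0$. Let $U_\theta$ be the direct sum over $j$ of the matrices $\operatorname{diag}(U_{\theta,j},a_{\theta,j})$. For each $y$, choose a piece $j$ and a point $z$ in it that projects to $q_y$. Let $V_y$ equal $\operatorname{diag}(L'_j(z),1)$ in block $j$ and zero elsewhere. This is a factorization of order at most $N$.

It remains to rescale it. Compress all the matrices to the sum of the ranges of the $U_\theta$, which does not change $\tr(U_\theta V_y)$. If this space is zero, there is nothing to prove. Otherwise, let $\bar U$ maximize the determinant over the convex hull of the $U_\theta$. Then $\bar U\succ0$, and first-order optimality gives $\tr(\bar U^{-1}(U_\theta-\bar U))\le0$, so that $\tr(\bar U^{-1}U_\theta)\le N$. Also $\tr(\bar UV_y)\le M_0$, since this number is a convex combination of the values $\ell_\theta(q_y)$. Replace $U_\theta$ by $\bar U^{-1/2}U_\theta\bar U^{-1/2}$ and $V_y$ by $\bar U^{1/2}V_y\bar U^{1/2}$. The new factors have traces at most $N$ and $M_0$, and the Frobenius norm of a PSD matrix is at most its trace. \qed

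\end{document}
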